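\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}

\DeclareMathOperator{\dep}{dep}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\res}{res}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Gr{\mathrm{Gr}}\def\Fr{\mathrm{Fr}}
\def\Bun{\mathrm{Bun}}\def\rd{\mathrm{d}}\def\sss{\mathrm{ss}}\def\spz{\mathrm{sp}}
\def\Z{\mathbb{Z}}\def\bA{\mathbb{A}}\def\bP{\mathbb{P}}
\def\Ql{\overline{\mathbb{Q}}_\ell}
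\def\fo{\mathfrak{o}}\def\fp{\mathfrak{p}}\def\fg{\mathfrak{g}}
\def\fa{\mathfrak{a}}\def\fm{\mathfrak{m}}\def\fn{\mathfrak{n}}\def\fR{\mathfrak{R}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}\def\cQ{\mathcal{Q}}\def\cS{\mathcal{S}}\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}\def\cY{\mathcal{Y}}\def\sB{\mathscr{B}}

\begin{document}

\title[Depth-comparison for arbitrary reductive groups]{Depth-comparison under the
Fargues--Scholze correspondence for arbitrary reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field $F$, with no
restriction on the ramification of $G$ or on the residual characteristic. We define an
upper-numbering version of the Moy--Prasad depth of a representation, and prove that it
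bounds the depth of the Fargues--Scholze parameter. When $F$ has characteristic zero, the
two are equal outside finitely many Bernstein components, and we give an exact formula
for their common value.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a non-archimedean local field $F$ of residual
characteristic $p$. Fix $\ell\ne p$, and let $\Pi(G,F)$ be the set of classes of irreducible
smooth $\Ql$-representations of $G(F)$. Fargues and Scholze \cite{FS} attach to each
$\pi\in\Pi(G,F)$ a semisimple parameter
\[
\phi_\pi\colon W_F\to{}^LG=G^\vee\rtimes\Gal(E_G/F),
\]
where $E_G$ is the field cut out by the Galois action on the based root datum. Our aim is
to read off from $\pi$ the number
\[
\dep(\phi_\pi):=\inf\{r>0:\phi_\pi(W_F^r)=1\}.
\]
This is the maximum of the depth defined in \cite[\S2]{AP} and of the last upper break of
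$E_G/F$.

The first guess is the Moy--Prasad depth $\dep(\pi)$. It is correct for tame tori \cite{Yu}
and for inner forms of $\GL_n$ \cite{ABPS}; for classical groups and large $p$ see \cite{Oi},
and for depth zero see \cite{DL}. The most general result of this kind is due to Cotner and
Feng \cite{CF}: $\dep(\phi_\pi)=\dep(\pi)$ if $G$ is tamely ramified and $p$ does not divide
the order of the Weyl group.

The guess fails in two ways. It fails for split groups when $p$ is small, already for
$\SL_2$ with $p=2$, see \cite{ABPS}, \cite{AMPS}. It also fails for wildly ramified groups,
already for induced tori \cite{MiPa}. For a Weil restriction from $E$ to $F$ of a group whose
correspondence preserves depth, Aubert and Plymen \cite{AP} show that $\dep(\pi)$ has to be
replaced by $\varphi_{E/F}(e(E/F)\dep(\pi))$, where $\varphi_{E/F}$ is the Hasse--Herbrand
function. Mishra \cite{Mi} has proposed more general depth-transfer functions.

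We treat both failures at once, by changing the filtration on $G(F)$. We use all
Galois-fixed points $x$ of the buildings of $G$ over extensions of $F$. Over a wild
extension these need not lie in the building over $F$, as Rousseau observed \cite{Ro}.
In section~\ref{sec:upper} we attach to them subgroups $G(F)_x^r$ in an upper numbering,
and hence an \emph{upper depth} $\dep^\sharp(\pi)$. Its definition does not involve $\phi_\pi$.

\begin{thm}\label{intro1}
For every $F$, every $G$ and every $\pi\in\Pi(G,F)$, we have
$\dep(\phi_\pi)\le\dep^\sharp(\pi)$.
\end{thm}

Suppose now that $F$ has characteristic zero. Fix an embedding of $G$ in a general linear
group. For $j\ge1$, let $K_j\subset G(F)$ and $\fg_j\subset\fg$ consist of the matrices
congruent to $1$ and to $0$ modulo $\fp_F^j$. Let $N=N(\pi)$ be the least $j$ with
$\pi^{K_j}\neq0$, and put $N'=\lceil 2N/3\rceil$. For large $N$, the logarithm is a group
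isomorphism $K_{N'}/K_N\simeq\fg_{N'}/\fg_N$. So there is a linear form $X\in\fg^*$ such that
\[
\chi_X\colon g\mapsto\Psi(X(\log g))
\]
is a character of $K_{N'}$ occurring in $\pi^{K_N}$. Here $\Psi$ is a fixed character of $F$,
trivial on $\fp_F$ but not on $\fo_F$. We call $X$ a \emph{dual element} of $\pi$. Over
$\overline F$, its semisimple part $X^\sss$ is a linear form on the Lie algebra of a maximal
torus $T$. We put
\[
\val(X):=\min_{\lambda\in X_*(T)}v\big(X^\sss(\rd\lambda)\big).
\]
Our main result is the following.

\begin{thm}\label{intro2}
Let $F$ have characteristic zero and let $G$ be any connected reductive $F$-group. There is
a constant $\rho_0$ such that, for every $\pi\in\Pi(G,F)$ with $\dep(\pi)>\rho_0$ and every
dual element $X$ of $\pi$,
\[
\dep(\phi_\pi)=\dep^\sharp(\pi)=-\val(X).
\]
\end{thm}

There is no hypothesis on $p$, on the ramification of $G$, or on the regularity of $X$. The
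excluded representations lie in finitely many Bernstein components. We do not compute
$\rho_0$, and we do not claim equality in small depth or in positive characteristic.

Both known failures are visible in this formula. For $G=\fR_{E/F}\GL_1$ and
$X=\Tr_{E/F}(\beta\,\cdot)$ we have $\val(X)=v(\beta)$, and the shift of valuations under the
trace produces the Hasse--Herbrand function of \cite{AP}. For $G=\SL_2$ and
$X=\tr(\beta\,\cdot)$ we have $\val(X)=v(\beta_1-\beta_2)$, where $\beta_1,\beta_2$ are the
eigenvalues of $\beta$. If $p=2$, these can be closer to each other than to any element of $F$.

Both theorems follow from Theorem~\ref{thm:type}, which computes $\phi_\pi$ on a ramification
group from a single eigenvector in $\pi$. The answer has the shape conjectured for tame groups
by Chen, DeBacker and Tsai \cite{CDT}. The geometry is in section~\ref{sec:disc}. In the spirit
of Deligne \cite{De} and Abbes--Saito \cite{AS}, we obtain $W_F^r$ as monodromy over a small
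disc in the Fargues--Fontaine curve. On this disc $G$ is split, and modifications of bundles
reduce to modifications on a projective line over $\overline{\mathbb F}_p$. In
section~\ref{sec:LLC} we deduce that certain excursion operators act by scalars which depend
only on the disc. These scalars can therefore be computed on a principal series over a
splitting field. Section~\ref{sec:App} gives a Hasse--Herbrand bound for all groups and an
application to functorial lifts. The appendix contains the calculation on the projective line.

\medskip
\textbf{Notation and conventions.}
For a local field $L$ we write $\fo_L,\fp_L,k_L$ for its integers, maximal ideal and residue
field, and $\breve L$ for the completion of its maximal unramified extension. We put $q=|k_F|$
and fix $\sqrt q\in\Ql$. The valuation $v$ on $\overline F$ has $v(F^\times)=\Z$, and all
Moy--Prasad groups $G(L)_{x,t}$ \cite{MP} are indexed by $v$. The reduced building is
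$\sB(G,L)$, and $\fg$ is the Lie algebra of $G$, an $F$-vector space. Ramification groups are
numbered as in \cite[IV]{Se}. We fix a nontrivial character $\Psi_0$ of $\mathbb F_p$.

\section{Depth in the upper numbering}\label{sec:upper}

\textsc{The Hasse--Herbrand function and the trace.}
Let $L/F$ be finite Galois, with group $\Gamma$, ramification index $e$, uniformizer $\varpi$
and trace $\Tr$. Put
\[
d=d(L):=\inf\{r>0:W_F^r\subset W_L\},\qquad s_0:=\psi_{L/F}(d),\qquad D:=ed-s_0 .
\]
Thus $s_0$ is the last lower break (zero if $L/F$ is tame), and the different has exponent
$D+e-1$. For $r>d$ and $j\in\Z$ we have, by \cite[III, IV]{Se},
\begin{equation}\label{eq:HH}
\psi_{L/F}(r)=e\int_0^r\frac{dt}{|\Gamma^t|}=er-D,\qquad W_F^r=W_L^{er-D},\qquad
\Tr(\fp_L^j)=\fp_F^{\lceil (j+D)/e\rceil}.
\end{equation}

We shall use the following fact from \cite[\S2]{CDT}: for any $\varepsilon>0$ and $j\ge1$ there
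is a finite Galois extension $L_1/F$ with $d(L_1)<\varepsilon$ and $j\mid e(L_1/F)$. We call
$L'=LL_1$ an \emph{$\varepsilon$-enlargement} of $L$. It satisfies
$\Gal(L'/F)^t\simeq\Gamma^t$ for $t\ge\varepsilon$. So in passing from $L$ to $L'$, the numbers
$d$ and $D/e$ increase by at most $\varepsilon$.

\medskip
\textsc{Galois models.}
A \emph{Galois model} of $G$ is a pair $x=(L,\cG)$, where $L/F$ is finite Galois and $\cG$ is a
split reductive $\fo_L$-model of $G_L$ such that $\fo_L[\cG]\subset L[G]$ is $\Gamma$-stable.
These are the $\Gamma$-fixed hyperspecial points of $\sB(G,L)$. A $\Gamma$-fixed point with
rational coordinates becomes hyperspecial over a suitable $\varepsilon$-enlargement.
Let $\fg_x$ be the Lie algebra of $\cG$. For $f\in L[G]$ and $X\in\fg^*\otimes L$ put
\[
v_x(f):=\max\{v(c):f\in c\,\fo_L[\cG]\},\qquad v_x(X):=\min\{v(X(Y)):Y\in\fg_x\}.
\]
The differential $\rd f$ of $f$ at the identity satisfies $v_x(\rd f)\ge v_x(f)$.

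\begin{defn}\label{def:upper}
For $r>d=d(L)$, let $G(F)_x^r$ be the set of $g\in G(F)$ such that
\begin{equation}\label{eq:upper}
v\big(f(g)-f(1)\big)\ \ge\ \min\big(r+v_x(\rd f),\ 2r-d+v_x(f)\big)
\end{equation}
for all $f\in F[G]$. The upper depth $\dep^\sharp(\pi)$ is the infimum of the numbers $r$ for
which there is a Galois model $x=(L,\cG)$ with $d(L)<r$ and $\pi^{G(F)_x^r}\ne0$.
\end{defn}

Only functions defined over $F$ are tested. This is how the Hasse--Herbrand function enters.

\begin{lem}\label{lem:group}
$G(F)_x^r$ is a compact open subgroup of $G(F)$, contained in $G(L)_{x,\,r-D/e}$.
\end{lem}

\begin{proof}
For $t>0$, the group $G(L)_{x,t}$ is defined by $v(f(g)-f(1))\ge t+v_x(f)$ for all $f\in L[G]$.
The right side of \eqref{eq:upper} is at least $r+v_x(f)$. Let $g\in G(F)^r_x$ and $f\in L[G]$,
with $b=f(g)-f(1)\neq0$. By \eqref{eq:HH} there is $c\in L$ with $v(cb)=-D/e$ and $\Tr(cb)=1$.
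Applying \eqref{eq:upper} to $\Tr(cf)$ gives $0\ge r+v(c)+v_x(f)$, that is,
$v(b)\ge r-D/e+v_x(f)$. This proves the inclusion.

Let $g,g'\in G(F)_x^r$ and $f\in F[G]$, and put $f_1(\cdot)=f(\cdot\,g')-f(\cdot)$. Since
$D/e\le d$, the inclusion gives $v_x(f_1)\ge r-d+v_x(f)$. Hence
\[
v\big(f(gg')-f(g)-f(g')+f(1)\big)=v\big(f_1(g)-f_1(1)\big)\ge 2r-d+v_x(f).
\]
So $G(F)^r_x$ is a closed submonoid of a compact group, hence a group. It contains
$G(F)\cap G(L)_{x,2r}$, so it is open.
\end{proof}

\textsc{Semisimple parts.}
The next lemma is essentially in \cite{KW}. We include a proof valid in every characteristic.

\begin{lem}\label{lem:ss}
Let $H$ be connected reductive over an algebraically closed field. Fix a maximal torus $T$ and
a Borel subgroup containing it, with nilpotent radical $\fn$. Every linear form $Y$ on
$\mathrm{Lie}\,H$ has a conjugate vanishing on $\fn$. The restriction $Y^\sss$ of such a
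conjugate to $\mathrm{Lie}\,T$ is unique up to the Weyl group.
\end{lem}

\begin{proof}
The form $Y$ gives a section of the homogeneous bundle with fibre $\fn^*$ on the flag variety.
Up to sign, the degree of the top Chern class is the order of the Weyl group, so the section
has a zero. Extend $Y^\sss$ by zero on the root spaces. Contraction by a regular cocharacter
shows that it lies in the closure of the orbit of $Y$. In an affine variety the orbit of a
$T$-fixed point is closed, an orbit closure contains only one closed orbit, and $T$-fixed
points in one orbit are conjugate under the normalizer of $T$.
\end{proof}

Let $X$ be an $\fo_L$-valued linear form on $\fg_x$, with reduction $\bar X$. Borel subgroups
over $\overline F$ extend over its valuation ring. Therefore
\begin{equation}\label{eq:red}
X^\sss\text{ is integral and reduces to }\bar X^\sss .
\end{equation}

\textsc{Types.}
Fix $x$, and $r>d$ such that $s:=er-D$ is an integer. Put $n:=s-s_0=e(r-d)$, so that
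$1\le n\le s$. Let $V\subset F[G]$ be a finite-dimensional subspace, stable under right
translation, such that $V_x:=V_L\cap\fo_L[\cG]$ generates $\fo_L[\cG]$. We call such a $V$
\emph{large}. Then $\cG\to\GL(V_x)$ is a closed immersion, and $\fg_x$ is a direct summand of
the $\Gamma$-stable order $\fa:=\End(V_x)$. The law
\[
m*m':=m+m'+m\Tr(m')
\]
makes $\varpi^s\fa$ a pro-$p$ group, and $m\mapsto1+\Tr m$ is a homomorphism onto an open
subgroup of $\GL(V)$. We have the subgroups
\[
\fm:=\varpi^s(\fg_x+\varpi^n\fa),\qquad \widetilde K:=\{m\in\fm:1+\Tr m\in G(F)\}.
\]
Sending $m$ to the class $\bar m$ of $\varpi^{-s}m$ gives a homomorphism $\fm\to\fg_x\otimes k_L$.

\begin{lem}\label{lem:K}
If $m\in\widetilde K$, then $g=1+\Tr m$ lies in $G(L)_{x,s/e}$ and satisfies \eqref{eq:upper}
for all $f\in V$.
\end{lem}

\begin{proof}
The first claim holds because $g\in1+\varpi^s\fa$. The linear form $\mu(b)=(bf)(1)$ on $\End(V)$
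is defined over $F$, restricts to $\rd f$ on $\fg$, and has valuation at least $v_x(f)$ on $\fa$.
Now $f(g)-f(1)=\Tr\mu(m)$. Apply \eqref{eq:HH}, noting that $(s+D)/e=r$ and $(s+n+D)/e=2r-d$.
\end{proof}

\begin{defn}\label{def:type}
Let $\bar X$ be a linear form on $\fg_x\otimes k_L$, and put
$\chi=\Psi_0\circ\tr_{k_L/\mathbb F_p}\circ\bar X$. A vector $w\ne0$ in a smooth representation
of $G(F)$ has type $(x,V,r,\bar X)$ if $(1+\Tr m)w=\chi(\bar m)w$ for all $m\in\widetilde K$.
\end{defn}

Replacing $L$ by an unramified extension does not change $d$, $s$ or $n$, and by transitivity
of the trace $w$ keeps its type. So we may, and shall, assume that $\bar X$ vanishes on the
nilpotent radical of a Borel subgroup of $\cG$. Let $T$ be a split maximal torus in that
subgroup. For $\gamma\in W_F^r=W_L^s$, write the image of $\gamma$ under the reciprocity map of
$L$ as $1+\bar\gamma\varpi^s$ modulo $\fp_L^{s+1}$, with $\bar\gamma\in k_L$. As in \cite{CDT},
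define $t_{\bar X}\colon W_F^r\to T^\vee\subset G^\vee$ by
\begin{equation}\label{eq:t}
\lambda(t_{\bar X}(\gamma))=\chi(\bar\gamma\,\rd\lambda),\qquad\lambda\in X_*(T)=X^*(T^\vee).
\end{equation}
As $\gamma\mapsto\bar\gamma$ is onto, $\lambda\circ t_{\bar X}$ is trivial if and only if
$\bar X^\sss(\rd\lambda)=0$.

\section{Monodromy over a disc in the Fargues--Fontaine curve}\label{sec:disc}

We keep $x,V,r,\bar X$ fixed. Let $k$ be the residue field of $\breve F$; all v-sheaves are over
$k$. Put $Q=|k_L|$. Let $C$ be the tilt of the completion of $\overline F$, and choose $a\in C$
with $a^\sharp=\varpi$. Let $\fo$ be the ring of integers of a finite extension of
$\mathbb Q_\ell$ containing $\sqrt q$ and the $p$-th roots of unity, and let $\Lambda$ be a
finite quotient of $\fo$.

\medskip
\textsc{The disc.}
For an affinoid perfectoid space $S=\Spa(R,R^+)$ over $C$, put
\[
B:=W_{\fo_L}(R^+),\qquad \bar R:=R^+/R^{\circ\circ},\qquad \xi:=\varpi-[a].
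\]
Let $\cY_S=\Spa B\setminus\{\varpi[a]=0\}$, with its $Q$-Frobenius $\Fr$. The curve
$\cX_{L,S}=\cY_S/\Fr$ is a $\Gamma$-cover of the Fargues--Fontaine curve $\cX_S$ of $F$. A map
$y\colon S\to\Spd\breve L$ is an untilt $R^{\sharp+}=B/\xi_y$, with $\xi_y$ primitive of degree
one. We write $o$ for the untilt given by $\xi$. Let
\[
U\subset\Spd\breve L\times\Spd C=\cY_C^\diamond
\]
be the open locus where $\xi$ maps into $\varpi^{s+1}R^{\sharp+}$. For $y\in U(S)$ we can take
$\xi_y=\xi-\varpi^s[a]c$ with $c\in B$.

Let $\Delta=\{|\xi|\le|\varpi|^{s+1}\}\subset\cY_S$. Its ring of functions is $A[1/\varpi]$,
where $A$ is the $[a]$-adic completion of $B[\xi/[a]^{s+1}]$. In $A$, the element $\varpi/[a]$
is a unit congruent to $1$ modulo $\varpi$. Put
\[
u:=\frac{\xi}{\varpi^s[a]},\qquad u':=u-c=\frac{\xi_y}{\varpi^s[a]}.
\]
Since $([a],\xi)$ is a regular sequence in $B$, we have
\[
A/\varpi=(R^+/a)[u],\qquad A/u=B/\xi,\qquad A/u'=B/\xi_y .
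\]
In particular $uu'$ is not a zero divisor, and $A/(uu')^j$ has no $\varpi$-torsion.

\begin{lem}\label{lem:mono}
The image of $\pi_1(U,o)$ in the absolute Galois group of $\breve L$ contains $W_F^r=W_L^s$.
\end{lem}

\begin{proof}
The image is closed, and an unramified extension of $L$ does not change $U$. So it is enough
to consider a totally ramified Galois extension $L'/L$, with group $I$ and uniformizer
$\varpi'$. Define $\xi'=\varpi'-[a']$ as above, with $S=\Spa C$. The points above $o$ are the
zeros of $\tau\xi'=\xi'+(\tau\varpi'-\varpi')$, $\tau\in I$, and $\xi$ is a unit times
$\prod_\tau\tau\xi'$. Put $t=\psi_{L'/L}(s)$, and let $i(\tau)$ be the normalized valuation of
$\tau\varpi'-\varpi'$. On $\Delta'=\{|\xi'|\le|\varpi'|^{t+1}\}$ we have
\[
|\xi|\le|\varpi'|^{\sum_\tau\min(t+1,\,i(\tau))}=|\varpi|^{s+1}
\]
by \cite[IV, \S3, Lemma 3]{Se}. So $\Delta'$ lies above $U$. It contains the zero of $\tau\xi'$
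for every $\tau\in I_t=I^s$. Finally $\Delta'$, like $U$, is connected: its Gauss norm is
multiplicative, since the residue ring is the domain $k[u]$. Hence the monodromy group
contains $I^s$.
\end{proof}

An element $\tau\in\Gamma$ acts on $\cX_{L,S}$ through the automorphism of $B$ which is $\tau$
on $\fo_L$ and sends $[b]$ to $[b^\theta]$. Here $\theta\in(1/Q,1]$ is a power of $q$, equal
to $1$ exactly when $\tau$ is in the inertia group. If $\theta Q^j\ne1$, then $\tau\Fr^j\xi$ and
$\tau\Fr^j\xi_y$ are units of $A$ times $[a^{\min(1,\theta Q^j)}]$. If $\tau\ne1$ is in the
inertia group, then $\tau\xi$ and $\tau\xi_y$ are units of $A$ times $\tau\varpi-\varpi$, which
divides $\varpi^{s_0+1}$. Hence, for $j\ge0$ and $(\tau,j)\neq(1,0)$,
\begin{equation}\label{eq:far}
\tau\Fr^j(1/u),\ \tau\Fr^j(1/u')\in\varpi^nA,\quad\text{and these tend to $0$ as $j\to\infty$.}
\end{equation}
We also see that no conjugate of the divisor $o+y$, other than itself, meets $\Delta$.

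\medskip
\textsc{Reduction of modifications.}
Let $f\colon\Gr\to U$ classify modifications $\cE$ of the trivial $G$-bundle on $\cX_S$ at $o$
and $y$. By the last remark, these are the modifications of the trivial $\cG$-bundle over
$A[1/\varpi]$ along $uu'=0$. So $\Gr$ is the same for $(G,F)$ and for $(G_L,L)$. Call a point of
$\Gr(S)$ \emph{integral} if it is given by an element $g\in\cG(A[1/uu'])$. The coset $g\,\cG(A)$
is then unique, because $A/(uu')^j$ has no $\varpi$-torsion.

Put $\bar G=\cG_k$, with Lie algebra $\bar\fg$. Let $\overline\Gr\to\bA^1=\Spec k[c]$ classify
modifications of the trivial $\bar G$-bundle on $\bP^1$ along $u(u-c)=0$. Through
$A\to\bar R[u]$, an integral point gives a point of $\overline\Gr(\bar R)$.

A \emph{tower} $Z\to\Gr$ classifies the following successive choices:
\begin{itemize}
\item a Bott--Samelson modification of the trivial bundle at $o$, starting from a fixed Borel
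subgroup of $\cG$;
\item $j\ge1$ Borel reductions at $y$ of the resulting bundle;
\item a Bott--Samelson modification at $y$, starting from the first of these reductions.
\end{itemize}
Each Bott--Samelson modification is attached to a word in the simple affine reflections and
an element of length zero \cite[\S VI.5]{FS}. The parahoric group schemes involved are defined
over $\Z[t]$ \cite{PZ}, so the same recipe makes sense over $A$ and over $k[u]$, with $t=u$ or
$t=u'$. Over $k[u]$ it gives a smooth projective $\bA^1$-scheme $\bar Z\to\overline\Gr$.

Each step in a tower chooses a point of $\bP^1$, or of the flag variety, over one of the two
untilts. If $S$ is strictly totally disconnected, such a point over $R^\sharp$ extends uniquely
to $R^{\sharp+}$, and locally on $S$ it lies in a translate of the big cell. So a point of
$Z(S)$ reduces to a point of $\bar Z(\bar R)$, and its image in $\Gr(S)$ is locally integral.
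The towers cover $\Gr$. Thus every point of $\Gr$ is v-locally integral.

An \'etale $\bar R$-algebra lifts uniquely to a complete \'etale $R^+$-algebra, whose generic
fibre is \'etale over $S$. By v-descent \cite{Sc} we obtain compatible morphisms of \'etale sites
\[
\nu\colon Z\to\bar Z,\qquad \nu\colon\Gr\to\overline\Gr,\qquad\nu\colon U\to\bA^1 ,
\]
the second on bounded parts.

Let $\bar\Omega\subset\overline\Gr$ be the open locus where the bundle on $\bP^1$ is trivial.
A point of $\bar\Omega$ is a map $\bar h\colon\bP^1\setminus\{0,c\}\to\bar G$ with
$\bar h(\infty)=1$. Write $\bar h=1+\res(\bar h)u^{-1}+\cdots$ at infinity. The equation
\begin{equation}\label{eq:Lang}
\Fr(\beta)-\beta=-\res(\bar h),\qquad\beta\in\bar\fg,
\end{equation}
defines a torsor $\bar\cA$ under $\fg_x\otimes k_L$. Let $\bar\cL$ be the sheaf of
$\Lambda$-modules attached to $\bar\cA$ and $\chi$, extended by zero to $\overline\Gr$. Let
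$\Omega$, $\cA$, $\cL$ be the pullbacks of $\bar\Omega$, $\bar\cA$, $\bar\cL$ by $\nu$.

Let $\varrho$ be a representation of $G^\vee$ over $\fo$. Let $\cK$ be the Satake sheaf of
$\varrho^\vee\boxtimes\varrho$ on $\Gr$, with coefficients in $\Lambda$.

\begin{prop}\label{prop:const}
The sheaves $R^if_*(\cL\otimes\cK)$ on $U$ are locally constant with finite stalks.
\end{prop}

\begin{proof}
Call a complex on $U$ \emph{good} if its cohomology sheaves have this property. Such sheaves
are stable under kernels, cokernels and extensions.

We first show that, for a tower $f_Z\colon Z\to U$, the complex $Rf_{Z*}\cL$ is good. By
Lemma~\ref{lem:app} it is enough to prove that $\nu^*$ commutes with direct image along each
step of the tower. We check this at a geometric point $\Spa(C',C'^+)$ of the base of the step.
The fibre is the generic fibre of a smooth projective scheme $H$ over the untilt of $C'^+$, and
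$\nu$ is given by the specialization map $\spz$ to the reduction $\bar H$ of $H$ modulo
topologically nilpotent elements. By base change on both sides, we need
\[
R\Gamma(\bar H,\cF)\simeq R\Gamma(H^{\rm ad},\spz^*\cF)
\]
for constructible $\cF$. By Huber \cite[\S3.5]{Hu}, $R\spz_*$ commutes with restriction to
locally closed subschemes of $\bar H$, and $R\spz_*\Lambda$ is the complex of algebraic nearby
cycles. The latter is $\Lambda$, as $H$ is smooth. Restricting to strata on which $\cF$ is
locally constant, we get $R\spz_*\spz^*\cF=\cF$, as required.

Now $\cK$ is the direct image of a twisted product of Satake sheaves on the convolution
Grassmannian \cite[\S VI.9]{FS}. On a twisted product $\Gr_\lambda\tilde\times\Gr_\mu$ of
Schubert cells, the cohomology sheaves of this twisted product are pulled back from finite
locally constant sheaves on $U$, by equivariance and universal local acyclicity
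\cite[\S\S VI.4, VI.6]{FS}. By d\'evissage and the projection formula, we may therefore assume
that $\Lambda$ is a field, and replace $\cK$ by the constant sheaf on
$\Gr_\lambda\tilde\times\Gr_\mu$, extended by zero.

Apply cohomological descent to the bundle of Borel reductions at $y$ of the intermediate
bundle. The spectral sequence lies in the first quadrant, so we may pass to the term of the
\v Cech nerve with $j$ reductions. There we cut both Schubert cells into Iwahori orbits, using
the first reduction for $\Gr_\mu$. Each piece is the complement, in a tower for reduced words,
of the union of the subtowers obtained by deleting one letter. All intersections of these
subtowers are towers. So the first paragraph of the proof applies to each term of the
resulting finite resolution.
\end{proof}

\textsc{Functions with given principal parts.}
For the rest of this section $S$ is strictly totally disconnected and $y\in U(S)$. Let
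$O\subset B$ be the ring of continuous maps $|S|\to\fo_L$. Then
$H^0(\cX_{L,S},\mathcal O)=O[1/\varpi]$ by \cite[II.2.5]{FS}. Fix $\theta_0\in\Z[1/p]$ with
$1/Q<\theta_0<1$. Let $z$ be the untilt $R_z^+=B/(\varpi-[a^{\theta_0}])$; modulo topologically
nilpotent elements this ring is $\bar R$.

Let $\cS$ be the $\fo_L$-module of meromorphic functions $\sigma$ on $\cX_{L,S}$, with poles
only along $o+y$, such that
\[
\sigma|_\Delta\in A[1/uu']\quad\text{and}\quad\sigma(z)\in\varpi^sR_z^+ .
\]
Let $\beta(\sigma)\in\bar R$ be the class of $\varpi^{-s}\sigma(z)$. Let $\res(\sigma)\in\bar R$
be the coefficient of $u^{-1}$ in the expansion at infinity of the reduction of
$\sigma|_\Delta$. Finally, let $P$ be the $B$-span of the monomials $u^{-i}u'^{-j}$ with
$i,j\ge0$ and $i+j\ge1$, so that $P^2$ is the span of those with $i+j\ge2$.

\begin{lem}\label{lem:add}
\begin{enumerate}
\item[{\rm (i)}] The sequence $0\to\varpi^sO\to\cS\to A[1/uu']/A\to0$ is exact.
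\item[{\rm (ii)}] If $\sigma\in\cS$, then $\sigma|_\Delta\in P+\varpi^nA$, and
$(\tau\sigma)|_\Delta\in\varpi^nA$ for $\tau\in\Gamma\setminus\{1\}$.
\item[{\rm (iii)}] If $\sigma\in\cS$, then $\beta(\sigma)^Q-\beta(\sigma)=-\res(\sigma)$.
\item[{\rm (iv)}] If $\sigma\in\cS$ and $\sigma|_\Delta\in P^2+\varpi^nA[1/uu']$, then
$\sigma(z)\in\varpi^sO+\varpi^{s+n}R_z^+$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\theta\in\{1,1/Q\}$ put
\[
B_\theta:=B[[\varpi/[a^\theta]]]
=\Big\{\sum_{i\ge0}[b_i]\varpi^i\in W_{\fo_L}(R):a^{\theta i}b_i\in R^+\Big\}.
\]
These series converge for $|\varpi|<|[a]|^\theta$. The map $\Fr-1\colon B_{1/Q}\to B_1$ is onto.
Indeed, on the graded pieces for the $\varpi$-adic filtration of $W_{\fo_L}(R)$ it is the map
$b\mapsto b^Q-b$ from $a^{-i/Q}R^+$ to $a^{-i}R^+$. This is onto, since finite \'etale covers of
$S$ split and $R^+$ is integrally closed in $R$.

Let $\eta\in P$. Both $1/u=-\varpi^s(1-\varpi/[a])^{-1}$ and
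$1/u'=-\varpi^s(1-\varpi/[a]+\varpi^sc)^{-1}$ lie in $\varpi^sB_1$. So we can choose
$b\in\varpi^sB_{1/Q}$ with $\Fr(b)-b=\eta$. The series
\[
\sigma_\eta:=b+\sum_{j\ge0}\Fr^j(\eta)
\]
is meromorphic for $|\varpi|<|[a]|^{1/Q}$, and is $\Fr$-invariant for $|\varpi|<|[a]|$. It
therefore defines a meromorphic function on $\cX_{L,S}$ with poles only along $o+y$. We have
$\tau b\in\varpi^sA$ for all $\tau\in\Gamma$. So \eqref{eq:far} shows that
$\sigma_\eta|_\Delta\in\eta+\varpi^nA$, and that $\sigma_\eta$ satisfies (ii).

At $z$, the elements $\varpi^{-s}\Fr^j(\eta)$ and $\varpi/[a^{1/Q}]$ are topologically
nilpotent. Hence $\sigma_\eta\in\cS$, and $\beta(\sigma_\eta)$ is the class of the constant
coefficient of $\varpi^{-s}b$. Dividing $\Fr(b)-b=\eta$ by $\varpi^s$ and reducing modulo
$\varpi$ gives (iii) for $\sigma_\eta$.

Since $A/u$ and $A/u'$ are quotients of $B$, the map $P\to A[1/uu']/A$ is onto. An element of
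$\cS$ without poles is constant, and its value at $z$ shows that it lies in $\varpi^sO$. This
proves (i). Every $\sigma$ is thus some $\sigma_\eta$ plus an element of $\varpi^sO$, which gives
(ii) and (iii). If $\eta\in P^2$, we can take $b\in\varpi^{2s}B_{1/Q}$, and then
$\sigma_\eta(z)\in\varpi^{2s}R_z^+$. Together with (i) and $n\le s$, this gives (iv).
\end{proof}

\textsc{Trivializations.}
Let $\mathbf 1\in\Omega$ be the trivial modification, over $o\in U$. The next proposition is the
link between $G(F)$ and the disc.

\begin{prop}\label{prop:triv}
There is an open and closed subset $\Omega^\circ\subset\Omega$ containing $\mathbf 1$, over which
$\cE$ is geometrically trivial, and a $\widetilde K$-torsor $\cT^\circ$ over $\Omega^\circ$ with maps
\[
\cT^\circ\to\mathrm{Isom}(\mathrm{triv},\cE),\qquad\cT^\circ\to\cA .
\]
They are equivariant for $m\mapsto1+\Tr m$ and $m\mapsto\bar m$ respectively, and they send some
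point above $\mathbf 1$ to the identity and to $\beta=0$.
\end{prop}

\begin{proof}
Let $g$ be an integral point of $\Omega(S)$. We write $\fa_A=\fa\otimes_{\fo_L}A$, and similarly
$\fa_O$. Let $\cT(S)$ be the set of $\sigma\in\fa\otimes_{\fo_L}\cS$ such that
\[
h:=1+\Tr\sigma\quad\text{satisfies}\quad h|_\Delta\in g\,\fa_A .
\]
Here $h$ is a meromorphic $\End(V)$-valued function on $\cX_S$. The group $\varpi^s\fa_O$ acts on
$\cT(S)$ by $\sigma*m=\sigma+m+\sigma\Tr m$, which replaces $h$ by $h(1+\Tr m)$.

\emph{Step 1: $\cT(S)$ is a torsor.}
Choose $J\ge1$ with $g\in(uu')^{-J}\fa_A$, and let $\cS_J\subset\cS$ be defined by
$\sigma|_\Delta\in(uu')^{-J}A$. By Lemma~\ref{lem:add}(ii), $\cT(S)$ is the fibre over $-1$ of the
additive map
\[
\Phi\colon\fa\otimes\cS_J\to\cQ:=(uu')^{-J}\fa_A/g\,\fa_A,\qquad\sigma\mapsto(\Tr\sigma)|_\Delta .
\]
Source and target are $\varpi$-torsion free and $\varpi$-adically complete. By
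Lemma~\ref{lem:add}(i),(ii), $\Phi$ preserves the $\varpi$-adic filtrations, and on each graded
piece it is the composite
\[
(\fa\otimes\cS_J)/\varpi\longrightarrow
\fa\otimes H^0\big(\bP^1_{R^+/a},\mathcal O(J[0]+J[c]-[\infty])\big)\longrightarrow\cQ/\varpi .
\]
The first arrow is restriction to $\Delta$. It is onto, with kernel
$\varpi^s\fa_O/\varpi^{s+1}\fa_O$. The second arrow computes
$R\Gamma(\bP^1,\bar\cE(-[\infty]))\otimes V_x^\vee$, where $\bar\cE$ is the vector bundle on
$\bP^1_{R^+/a}$ defined by $g$ and $V_x$. As $g\in\Omega$, this bundle is trivial on geometric
fibres, so the second arrow is bijective.

Hence $\Phi$ is onto, and the graded pieces of $\ker\Phi$ are those of $\varpi^s\fa_O$. For
$\sigma\in\cT(S)$, the map $m\mapsto m+\sigma\Tr m$ from $\varpi^s\fa_O$ to $\ker\Phi$ is the
identity on graded pieces, so it is bijective. This proves Step 1. The construction is
functorial in $S$, so it defines a $\varpi^s\fa$-torsor $\cT$ over $\Omega$.

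\emph{Step 2: $h$ trivializes the vector bundle $\cE_V$.}
Modulo $\varpi$, $h$ is a map from the trivial bundle to $\bar\cE$ which is the identity at
infinity. It is therefore an isomorphism, and over $\bar R$ it equals $\bar h$. So $g^{-1}h$ is
invertible in $\fa_A$. At a geometric point $\det g$ is a unit of $A$ times $u^iu'^j$, and
$\deg\cE_V=-i-j=\deg\bar\cE=0$. Thus $\det h$ is a nonzero section of a line bundle of degree
zero, and has no zero.

\emph{Step 3: passage to $G$.}
As $V$ is faithful, $\cE$ is semistable over $\Omega$. The semistable locus of $\Bun_G$ is a
disjoint union of open strata \cite[\S III.4]{FS}, so $\cE$ is geometrically trivial exactly on an
open and closed subset of $\Omega$. There, the relative position of
$\mathrm{Isom}(\mathrm{triv},\cE)$ and of the image of $\cT$ is a locally constant function with
values in the discrete set $G(F)\backslash\GL(V)/(1+\Tr\varpi^s\fa)$. Let $\Omega'$ be the open and
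closed set where it is trivial. Over $\Omega'$, the $\sigma$ for which $h$ has values in $G$ form a
subtorsor $\cT_G$, under the inverse image of $G(F)$ in $\varpi^s\fa$.

\emph{Step 4: passage to $\fm$.}
Let $\sigma\in\cT_G(S)$, and let $\mu\colon\fa\to\fo_L$ be a linear form vanishing on $\fg_x$.
Then $\mu$ is the differential at $1$ of a polynomial on $\fa$, with coefficients in $\fo_L$,
which vanishes on $\cG$. By Lemma~\ref{lem:add}(ii) there is $\eta\in\fa\otimes P$ with
$h\equiv1+\sigma\equiv1+\eta$ modulo $\varpi^n\fa_A$. Evaluating the polynomial at $h$ gives
$\mu(\sigma)|_\Delta\in P^2+\varpi^nA[1/uu']$. By Lemma~\ref{lem:add}(iv),
\[
\sigma(z)\in\varpi^s\fa_O+\fm\otimes R_z^+ .
\]
Now $(\sigma*m)(z)\equiv\sigma(z)+m$ modulo $\varpi^{2s}$. So over $\Omega'$ the condition
$\sigma(z)\in\fm\otimes R_z^+$ defines a subtorsor $\cT_\fm\subset\cT$ under the open subgroup $\fm$.

Let $\Omega^\circ\subset\Omega'$ be the open and closed set over which $\cT_G$ and $\cT_\fm$ meet,
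and let $\cT^\circ$ be their intersection. The required maps are $\sigma\mapsto h$ and
$\sigma\mapsto\beta(\sigma)\in\fg_x\otimes\bar R$; the latter satisfies \eqref{eq:Lang} by
Lemma~\ref{lem:add}(iii) and Step 2. Above $\mathbf 1$ we take $\sigma=0$.
\end{proof}

\section{Depth-comparison under the Fargues--Scholze correspondence}\label{sec:LLC}

\textsc{Excursion operators.}
Let $\varrho$ be a representation of ${}^LG$ over $\fo$. We use the following results of \cite{FS}.
\begin{enumerate}
\item[(a)] With coefficients in $\Lambda$, the Hecke functor $T_{\varrho^\vee\boxtimes\varrho}$ is
given by pullback, tensor product with the Satake sheaf, and proper direct image. Its values
descend from $\Bun_G\times(\mathrm{Div}^1)^2$ to $\Bun_G\times[*/W_F^2]$. Over $\Spd\breve L$, the
Satake functor of $G$ is that of $G_L$ composed with restriction to $G^\vee$, compatibly with
tensor products (\S\S VI.11, IX.2).
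\item[(b)] Let $\gamma\in W_F$. The composite of the unit $1\to\varrho^\vee\otimes\varrho$, the
action of $(1,\gamma)$, and the evaluation $\varrho^\vee\otimes\varrho\to1$ defines an element
$\mathfrak z_\gamma$ of the Bernstein centre of $G(F)$ over $\fo$, compatibly with change of
coefficients. It acts on $\pi\in\Pi(G,F)$ by $\tr\varrho(\phi_\pi(\gamma))$ (\S\S IX.4, IX.5).
\item[(c)] The map $\pi\mapsto\phi_\pi$ is given by class field theory for tori, and is compatible
with parabolic induction (Theorem I.9.6). The reciprocity map in \eqref{eq:t} is normalized
accordingly.
\end{enumerate}

\begin{thm}\label{thm:type}
Let $F$ and $G$ be arbitrary. If $\pi\in\Pi(G,F)$ contains a vector of type $(x,V,r,\bar X)$, then,
for every algebraic representation $\varrho$ of ${}^LG$,
\[
\varrho\circ\phi_\pi|_{W_F^r}\ \simeq\ \varrho\circ t_{\bar X}.
\]
In particular, $\phi_\pi$ is trivial on $W_F^r$ if and only if $\bar X^\sss=0$.
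\end{thm}

\begin{proof}
We may assume that $\varrho$ is defined over $\fo$. Let $\gamma\in W_F^r$, and lift it to
$\tilde\gamma\in\pi_1(U,o)$ by Lemma~\ref{lem:mono}. By Proposition~\ref{prop:const},
$\tilde\gamma$ acts on the stalk at $o$ of $\cM:=R^0f_*(\cL\otimes\cK)$. Over $o$, the sheaf $\cK$
is the Satake sheaf of $\varrho^\vee\otimes\varrho$. The Satake sheaf of the trivial representation
is supported at $\mathbf 1$, where $\cL$ is trivialized by $\beta=0$. So the unit and the evaluation
give maps
\begin{equation}\label{eq:kappa}
\Lambda\longrightarrow\cM_o\xrightarrow{\ \tilde\gamma\ }\cM_o\longrightarrow\Lambda .
\end{equation}
Their composite is a scalar $\kappa_\Lambda$. It depends only on $L,\varpi,a,s,\cG,\bar X$,
$\tilde\gamma$ and $\varrho|_{G^\vee}$, and not on the $F$-structure of $G_L$.

Let $K\subset G(F)$ be the image of $\widetilde K$. It is compact and open, and by hypothesis
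$\chi$ descends to $K$. Let $\mathrm I$ be the compact induction of $\chi$ from $K$ to $G(F)$, over
$\fo$, and let $w_0$ be its canonical generator. We claim that
\begin{equation}\label{eq:claim}
\mathfrak z_\gamma w_0=\kappa_\Lambda w_0\quad\text{in }\mathrm I\otimes\Lambda .
\end{equation}
View $\mathrm I\otimes\Lambda$ as a sheaf on the open stratum of trivial bundles in $\Bun_G$, extend
it by zero, and let $\cF$ be its pullback to $\Gr$. By (a), the sheaf $R^0f_*(\cF\otimes\cK)$ on $U$
comes from a smooth representation of $W_F$, and $\mathfrak z_\gamma$ is given by \eqref{eq:kappa}
with $\cF$ in place of $\cL$.

Let $\cL^\circ$ be the direct summand of $\cL$ supported on $\Omega^\circ$. By
Proposition~\ref{prop:triv}, over $\Omega^\circ$ we have
\[
\cL^\circ=\cT^\circ\times^{\widetilde K}\Lambda w_0\ \subset\
\cT^\circ\times^{\widetilde K}(\mathrm I\otimes\Lambda)=\cF .
\]
As $\Omega^\circ$ is open, this is a map $\cL^\circ\to\cF$ on $\Gr$, and at $\mathbf 1$ it sends $1$
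to $w_0$. The induced map on direct images commutes with the unit, with the evaluation and with
$\tilde\gamma$. Since $\mathbf 1\in\Omega^\circ$, replacing $\cL$ by $\cL^\circ$ does not change the
composite \eqref{eq:kappa}. This proves \eqref{eq:claim}.

As $\mathrm I$ is a free $\fo$-module, we get $\mathfrak z_\gamma w_0=\kappa w_0$ with
$\kappa=\lim\kappa_\Lambda\in\fo$. There is a nonzero map $\mathrm I\to\pi$, so
$\tr\varrho(\phi_\pi(\gamma))=\kappa$ by (b).

To find $\kappa$, apply the same argument to the group $G_L$ over $L$, with the model $\cG$, the
trivial extension $L/L$, and $s$ in place of $r$. The data defining $\kappa$ are unchanged. Let
$H$ be the kernel of $\cG(\fo_L)\to\cG(\fo_L/\varpi^s)$, and view $\chi$ as a character of $H$. We
obtain $\kappa=\tr\varrho(\phi_{\pi'}(\gamma))$ for every $\pi'\in\Pi(G_L,L)$ containing $\chi$.

Extend $\chi|_{T(L)\cap H}$ to a character $\vartheta$ of $T(L)$, and induce it from the Borel
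subgroup $B_0$ chosen before \eqref{eq:t}. By that choice, $\chi$ and $\vartheta$ agree on
$B_0(L)\cap H$. So the induced representation has a $\chi$-eigenvector supported on $B_0(L)H$.
Some irreducible subquotient $\pi'$ then contains $\chi$. By (c), $\phi_{\pi'}$ restricts to
$t_{\bar X}$ on $W_L^s$. Thus $\tr\varrho(\phi_\pi(\gamma))=\tr\varrho(t_{\bar X}(\gamma))$ for all
$\gamma\in W_F^r$. Both representations have finite image, so they are isomorphic.
\end{proof}

\textsc{The inequality.}

\begin{proof}[Proof of Theorem~\ref{intro1}]
Let $w\neq0$ be fixed by $G(F)_x^r$, and let $r'>r$ be rational. Choose an
$\varepsilon$-enlargement $L'$ of $L$ with $\varepsilon<r'-r$ and $e(L'/F)r'\in\Z$, and let $x'$
be the base change of $x$. Then $d(L')<r'$ and $2r'-d(L')\ge2r-d(L)$, so
$G(F)_{x'}^{r'}\subset G(F)_x^r$.

For $V$ large, let $C_V$ be the set of $g\in G(F)\cap\cG(\fo_L)$ which satisfy \eqref{eq:upper} for
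$(x',r')$ and all $f\in V$. These compact sets form a decreasing directed family with intersection
$G(F)_{x'}^{r'}$. The stabilizer of $w$ is open, so it contains some $C_V$. By Lemma~\ref{lem:K},
$w$ has type $(x',V,r',0)$. By Theorem~\ref{thm:type}, $\phi_\pi(W_F^{r'})=1$. Hence
$\dep(\phi_\pi)\le r$.
\end{proof}

\textsc{The exact formula.}
We now assume that $F$ has characteristic zero.

\begin{lem}\label{lem:model}
Let $Y\in\fg^*$ with $Y^\sss\ne0$. There is a Galois model $x$ with $v_x(Y)=\val(Y)$. Moreover
$v_x(Y')=\val(Y')=v_x(Y)$ for all $Y'$ near $Y$.
\end{lem}

\begin{proof}
Identify $\fg^*$ with $\fg$ by an invariant form, and write the Jordan decomposition
$Y=Y_s+Y_n$. Let $T$ be a maximal $F$-torus fixing $Y_s$, and let $L/F$ be a Galois extension
splitting $T$. In the apartment of $T$, the barycentre of the $\Gamma$-orbit of a vertex is
rational and $\Gamma$-fixed. After enlarging $L$ it gives a Galois model $x$. Since $Y_s$ vanishes
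on the root spaces, $v_x(Y_s)=\val(Y)$.

By Jacobson--Morozov, an $F$-cocharacter of the centralizer of $Y_s$ contracts $Y_n$ to $0$.
Conjugating $x$ by a suitable $F$-rational value of it, we get $v_x(Y_n)>v_x(Y_s)$. This proves the
first claim. The second holds as soon as $v_x(Y'-Y)>v_x(Y)$, by \eqref{eq:red}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro2}]
If $N(\pi)$ is bounded then so is $\dep(\pi)$. It is therefore enough to treat $N=N(\pi)$ large.
Let $\Sigma$ be the compact set of $Y\in\fg^*$ with $Y(\fg_1)\subset\fp_F$. For each $Y\in\Sigma$ we
choose a neighbourhood, as follows.
\begin{itemize}
\item If $Y^\sss=0$, Jacobson--Morozov gives $g_0\in G(F)$ with
$Y(\Ad(g_0)\fg_1)\subset\fp_F^2$. We take a neighbourhood on which this persists.
\item If $Y^\sss\ne0$, we take a model $x$ and a neighbourhood as in Lemma~\ref{lem:model}. We
also choose a large $V$ and an $F$-linear projection $\mathrm{pr}\colon\End(V)\to\fg$.
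\end{itemize}
Finitely many of these neighbourhoods cover $\Sigma$. The words ``large'' and $O(1)$ below refer
to bounds depending only on this finite set of choices.

Let $X$ be a dual element of $\pi$, and let $w\in\pi^{K_N}$ be a $\chi_X$-eigenvector. Let
$\varpi_F$ be a uniformizer of $F$. Since $\Psi\circ X$ is trivial on $\fg_N=\varpi_F^{N-1}\fg_1$, we
have $\varpi_F^{N-1}X\in\Sigma$.

We exclude neighbourhoods of the first kind by the usual argument for minimal types \cite{MP}. If
$\varpi_F^{N-1}X$ lay in one, then $\chi_X$ would be trivial on $g_0K_{N-1}g_0^{-1}$, which is
contained in $K_{N'}$ for large $N$. Then $g_0^{-1}w$ would be fixed by $K_{N-1}$, contradicting the
choice of $N$.

So for one of the chosen models $x$ we have
\[
r:=-\val(X)=-v_x(X)=N+O(1).
\]
For large $N$ we have $r>d$, and $s=er-D$ is an integer. By \eqref{eq:HH}, the character
$Y\mapsto\Psi(\Tr X(\varpi^sY))$ of $\fg_x$ equals $\Psi_0\circ\tr_{k_L/\mathbb F_p}\circ\bar X$,
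where $\bar X$ is the reduction of a unit multiple of $\varpi^{er}X$. By \eqref{eq:red},
$\bar X^\sss\ne0$.

Put $\mu=X\circ\mathrm{pr}$. Its valuation on $\fa$ is at least $-r-O(1)$. Let
$g\in G(F)\cap G(L)_{x,s/e}$. For large $N$ we have $g\in K_{N'}$. In $\End(V)$, the element
$\log g-(g-1)$ has valuation at least $2r-O(1)$. Hence
\begin{equation}\label{eq:lin}
gw=\chi_X(g)w=\Psi(\mu(g-1))w .
\end{equation}

First take $g=1+\Tr m$ with $m\in\widetilde K$, and write $m=\varpi^sY+\varpi^{s+n}b$ with
$Y\in\fg_x$ and $b\in\fa$. Then $\mu(\varpi^{s+n}b)$ has valuation at least $r-O(1)>0$. So
\eqref{eq:lin} says that $w$ has type $(x,V,r,\bar X)$. By Theorem~\ref{thm:type}, $\phi_\pi$ is
nontrivial on $W_F^r$, and $\dep(\phi_\pi)\ge r$.

Next take $g\in G(F)_x^{r'}$ with $r'>r$; this is allowed by Lemma~\ref{lem:group}. As a regular
function on $G$, $\mu$ has differential $X$. So \eqref{eq:upper} gives
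\[
v(\mu(g-1))\ge\min\big(r'-r,\ r-O(1)\big)>0 .
\]
Thus $g$ fixes $w$, and $\dep^\sharp(\pi)\le r$. By Theorem~\ref{intro1},
$r\le\dep(\phi_\pi)\le\dep^\sharp(\pi)\le r$.
\end{proof}

\section{Applications}\label{sec:App}

\subsection{A Hasse--Herbrand bound}
Here $F$ has any characteristic.

\begin{cor}\label{cor:HH}
Let $E/F$ be a finite Galois extension which splits $G$. Suppose that $\pi\in\Pi(G,F)$ has a
nonzero vector fixed by $G(F)\cap G(E)_{y,\rho+}$, where $y\in\sB(G,E)$ is Galois-fixed and
$\rho\ge0$. Then
\[
\dep(\phi_\pi)\le\dep^\sharp(\pi)\le\max\big(d(E),\ \varphi_{E/F}(e(E/F)\rho)\big).
\]
\end{cor}

\begin{proof}
Let $r$ exceed the right side, and choose $\rho'$ with $\rho<\rho'<\psi_{E/F}(r)/e(E/F)$. Choose a
rational Galois-fixed point $x$ in the facet of $y$, so near to $y$ that
$G(E)_{x,\rho'}\subset G(E)_{y,\rho+}$. Over a suitable $\varepsilon$-enlargement $L$ of $E$, the point
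$x$ is a Galois model. For small $\varepsilon$ we have $d(L)<r$ and $r-D/e\ge\rho'$. As $G$ splits
over $E$, we have $G(E)\cap G(L)_{x,\rho'}=G(E)_{x,\rho'}$. So $G(F)_x^r$ fixes the given vector, by
Lemma~\ref{lem:group}. Now apply Theorem~\ref{intro1}.
\end{proof}

If $G$ is the Weil restriction of a split $E$-group, then Fintzen's appendix to \cite{AP} shows
that the hypothesis holds with $\rho=\dep(\pi)$. For $G=\fR_{E/F}\GL_n$ the bound is then an
equality, by the main formula of \cite{AP}. So the function $\varphi_{E/F}(e(E/F)\rho)$ cannot be
lowered.

\subsection{Functorial lifts}
Here $F$ has characteristic zero.

\begin{cor}\label{cor:lift}
Let $\pi$ and $X$ be as in Theorem~\ref{intro2}, put $r=-\val(X)$, and let $\varrho$ be an algebraic
representation of ${}^LG$. The codimension of the $W_F^r$-invariants in $\varrho\circ\phi_\pi$ is the
number of weights $\lambda$ of $\varrho$, counted with multiplicity, such that
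$v(X^\sss(\rd\lambda))=-r$. In particular, $\dep(\varrho\circ\phi_\pi)=\dep(\phi_\pi)$ if and only if
there is such a weight.
\end{cor}

\begin{proof}
We saw that $\pi$ has a vector of type $(x,V,r,\bar X)$, with $\bar X$ the reduction of a unit
multiple of $\varpi^{er}X$. Apply Theorem~\ref{thm:type}, \eqref{eq:t} and \eqref{eq:red}.
\end{proof}

As an example, let $E/F$ be quadratic and $G=\fR_{E/F}\GL_n$. Write
$X=\Tr_{E/F}\tr(\beta\,\cdot)$, and let $\beta_i$ and $\beta_j'$ be the eigenvalues of $\beta$ and of
its Galois conjugate. The weights of the Asai representation give the numbers $\beta_i+\beta'_j$.
So, in large depth, the Asai lift has depth $r$ if and only if one of these sums has valuation
$-r$. The formula for the Asai lift in \cite[\S4.3]{AP} needs this condition: for $n=1$ the lift is
restriction to $F^\times$, which can be trivial for characters of arbitrarily large depth.

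\appendix
\section{Hecke transforms on the projective line}

We use the notation of section~\ref{sec:disc} and work over $k$. For a function $b$ on a
$k$-scheme, $\cL_b$ denotes the pullback by $b$ of the Artin--Schreier sheaf of $\Psi_0$.

\begin{lem}\label{lem:app}
For every tower, the direct image on $\bA^1$ of the pullback of $\bar\cL$ to $\bar Z$ has locally
constant cohomology sheaves.
\end{lem}

\begin{proof}
Let $\cB$ be the stack of $\bar G$-bundles on $\bP^1$ trivialized over the divisor $2[\infty]$. Put
$t=1/u$ and $J=\bar G(k[t]/t^2)$. The group $\bar\fg=\ker(J\to\bar G)$ acts on $\cB$. The trivial
bundles form an open substack isomorphic to $\bar\fg$. For a suitable sign $Y=\pm\bar X$, the sheaf
$\bar\cL$ is the pullback by $\overline\Gr\to\cB$ of the extension by zero $\cF_0$ of $\cL_Y$ from
this substack.

Let $\cC$ be the class of bounded constructible complexes $\cF$ on $\cB$ which vanish outside a
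quasi-compact open substack, and whose pullback by the action of $\bar\fg$ is isomorphic to
$\cF\boxtimes\cL_Y$. It contains $\cF_0$. Let $\cC'$ be the triangulated category on $\cB\times\bA^1$
generated by the complexes $\cF\boxtimes\cL_{bc}$, with $\cF\in\cC$ and $b\in k$. The translations
$u\mapsto u+c$ fix $2[\infty]$ pointwise, so they define an action $\alpha\colon\cB\times\bA^1\to\cB$.
We claim that
\begin{equation}\label{eq:transl}
\alpha^*\cF\in\cC'\quad\text{for all }\cF\in\cC .
\end{equation}

We may assume that $\cF$ is a sheaf, extended by zero from the stratum where the bundle is the
pushout of $\mathcal O([\infty])$ by a cocharacter $\lambda$. This stratum is $H\backslash J$, where $H$
is the automorphism group of the bundle; $H$ is smooth and connected. The bundle is equivariant for
translations, which multiply the generator $u$ of $\mathcal O([\infty])$ at infinity by $1+ct$. So
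translation by $c$ sends $j\in J$, with image $g\in\bar G$, to
\[
\lambda(1\pm ct)\,j=j\,\big(1\pm ct\Ad(g^{-1})\rd\lambda\big).
\]
On $J\times\bA^1$ we therefore have $\alpha^*\cF\simeq\cF\otimes\cL_{\pm b(j)c}$, where
$b(j)=Y(\Ad(g^{-1})\rd\lambda)$.

Let $\mathfrak u$ be the sum of the root spaces on which $\lambda$ is positive. The image of $H$ in $J$
contains $1+t\mathfrak u$. So $\cF$ is constant on $j(1+t\Ad(g^{-1})\mathfrak u)$. If $\cF_j\ne0$, this
forces $Y\circ\Ad(g^{-1})$ to vanish on $\mathfrak u$. By Lemma~\ref{lem:ss}, we can conjugate this form
under the centralizer of $\lambda$ so that it vanishes on the nilpotent radical of a Borel subgroup.
This does not change its value on $\rd\lambda$. Hence $b(j)$ is the value on $\rd\lambda$ of a Weyl
conjugate of $Y^\sss$.

Thus $b$ takes finitely many values on the closure of the support of $\cF$. Its level sets there are
open and closed, hence stable under $H$ and $\bar\fg$. So we may assume that $b$ is constant. Pullback
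of sheaves along a torsor under a smooth connected group is fully faithful, so the isomorphism
$\alpha^*\cF\simeq\cF\boxtimes\cL_{\pm bc}$ descends to the stratum. This proves \eqref{eq:transl}.

The last two stages of the tower define a Hecke transform $T$ from complexes on $\cB$ to complexes on
$\cB\times\bA^1$, with modification at $u=c$. Its fibre $T_0$ at $c=0$ preserves $\cC$. By translation,
\[
T=\tilde\alpha^*\circ(T_0\times\mathrm{id})\circ\alpha^*,\qquad\text{where }
\tilde\alpha(\cE,c)=(\alpha(\cE,-c),c).
\]
Applying \eqref{eq:transl} twice, we get $T\cF_0\in\cC'$. Let $\bar Z_1$ be the projective $k$-variety
given by the first stage of the tower. The complex in the statement is obtained by pulling $T\cF_0$
back to $\bar Z_1\times\bA^1$ and pushing forward to $\bA^1$. This operation sends
$\cF\boxtimes\cL_{bc}$ to $R\Gamma(\bar Z_1,\cF)\otimes\cL_{bc}$, which has locally constant cohomology.
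\end{proof}

\end{document}
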